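\documentclass[oneside,10pt,leqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}

\def\ga{\mathfrak{a}}
\def\gb{\mathfrak{b}}
\def\gg{\mathfrak{g}}
\def\gh{\mathfrak{h}}
\def\gl{\mathfrak{l}}
\def\gm{\mathfrak{m}}
\def\gn{\mathfrak{n}}
\def\gp{\mathfrak{p}}
\def\gq{\mathfrak{q}}
\def\gr{\mathfrak{r}}
\def\gs{\mathfrak{s}}
\def\gu{\mathfrak{u}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cO{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\cU{\mathcal{U}}
\def\cW{\mathcal{W}}
\def\cZ{\mathcal{Z}}
\def\Re{{\rm Re}\,}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gr}{gr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\git}{/\!\!/}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
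\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\begin{document}

\title{Weakly Commutative Spaces and Bounded Multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $L^2$ space of a weakly symmetric Riemannian manifold is multiplicity
free. That fails for indefinite metrics. We show that what survives is
boundedness of the multiplicities, and we characterize this property for all
algebraic homogeneous spaces. Let $G$ be any real linear algebraic group, $H$
any algebraic subgroup, and $\chi$ a unitary character of $H$. We prove that
$\Ind_H^G\chi$ has bounded multiplicities if and only if $G$ acts
coisotropically on the twisted cotangent bundle of $G/H$. In that case the
invariant differential operators commute. It follows that algebraic weakly
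symmetric spaces of every signature have bounded multiplicities. These include
the nonreductive algebraic symmetric spaces and all the nilmanifolds
classified by Wolf and Chen.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Selberg \cite{S1956} singled out the weakly symmetric Riemannian manifolds
because their invariant differential operators commute. For $G/H$ with $G$
connected and $H$ compact, this property is now well understood. It holds
just when $L^2(G/H)$ is multiplicity free, and also just when the invariant
functions on $T^*(G/H)$ Poisson commute. See \cite{V2001}, \cite{R2003} and
\cite{W2007}.

Much less is known when $H$ is noncompact. Wolf and Chen \cite{WC2018} found
many weakly symmetric pseudo--Riemannian nilmanifolds as real forms of
complexified Riemannian ones. They raised the problem of relating weak
symmetry, in indefinite signature, to the several possible notions of
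commutative space. One candidate is the generalized Gelfand property of
Thomas and van Dijk \cite{vD2009}: every irreducible unitary representation
has at most one $H$--fixed distribution vector up to scalars. This was
recently established for connected complex reductive symmetric spaces
(\cite{LXY2026}, \cite{Ge2026}). In general it is too much to ask. Real forms
of commutative spaces can have $L^2$ multiplicities greater than one, and a
single representation can have infinitely many independent $H$--fixed
distribution vectors (Examples \ref{ex1} and \ref{ex2}).

We show that the property which does persist is boundedness of the $L^2$
multiplicities. It has an exact geometric description, which requires no
metric and no structural hypothesis on the algebraic groups involved.

By an {\em algebraic group} we mean a subgroup of finite index in the real
points of a linear algebraic group defined over $\R$. Such groups are of
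type I \cite{Di1957}. For a unitary representation $\Pi$ on a separable
Hilbert space we write $m(\Pi)$ for the essential supremum of the
multiplicities in its direct integral decomposition. We say that $\Pi$ has
{\em bounded multiplicities} if $m(\Pi)<\infty$.

\begin{definition}\label{wc-def}
Let $H\subset G$ be algebraic groups and let $\chi$ be a unitary character of
$H$, with differential $\sqrt{-1}f$. Put
$\Gamma=\{\eta\in\gg^* : \eta|_\gh=f\}$. Then $(G,H,\chi)$ is
{\bf weakly commutative} if the coadjoint orbits satisfy
$$
\dim G\cdot\eta=2\dim H\cdot\eta\quad\text{for generic }\eta\in\Gamma .
$$
When $\chi=1$ we say that $G/H$ is weakly commutative.\hfill$\diamondsuit$
\end{definition}

Consider the twisted cotangent bundle $G\times_H\Gamma$. At $[1,\eta]$ the
symplectic orthogonal of the $G$--orbit has dimension
$\dim G/H-\dim H\cdot\eta$, and it meets the tangent space of the orbit in
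$\gg_\eta/\gh_\eta$. The difference of the two dimensions is
$\dim G\cdot\eta-2\dim H\cdot\eta$. So weak commutativity says that the
generic $G$--orbits in $G\times_H\Gamma$ are coisotropic.

\begin{theorem}\label{main}
Let $H\subset G$ be algebraic groups and $\chi$ a unitary character of $H$.
The unitarily induced representation $\Ind_H^G\chi$ has bounded
multiplicities if and only if $(G,H,\chi)$ is weakly commutative. In that
case the algebra of $G$--invariant differential operators on $\chi$--twisted
half--densities over $G/H$ is commutative.
\end{theorem}

The principle that coisotropy should govern multiplicities goes back to
Guillemin and Sternberg \cite{GS1984}. For general $G$ and $H$, questions
relating the invariant operators to the coadjoint geometry were put by Duflo
\cite{D1986}. Several cases of Theorem \ref{main} were known.
\begin{itemize}
\item For compact $H$ and $\chi=1$, see Vinberg \cite{V2001} and Rybnikov
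\cite{R2003}.
\item For nilpotent $G$ it is due to Corwin, Greenleaf and Gr\'elaud
(\cite{CGG1987}, \cite{CG1992}; see also \cite{FLMM2003}). Lipsman studied
the multiplicities for completely solvable groups \cite{Li1990} and for
certain further classes (\cite{Li1993}, \cite{Li1996}).
\item For symmetric spaces, commutativity of the operators is due to Duflo
\cite{D1979}. Benoist \cite{Be1984} treated the multiplicities for
exponential $G$, and van den Ban \cite{vdB1987} for semisimple $G$.
\item For reductive $G$, Kobayashi and Oshima \cite{KO2013} proved that the
multiplicities in $C^\infty(G/H)$ are bounded just when $G_\C/H_\C$ is
spherical. Kitagawa \cite{Ki2021} proved the $L^2$ criterion, in terms of
coisotropy, when both $G$ and $H$ are reductive. This is the closest earlier
result.
\end{itemize}
To our knowledge neither implication, nor the assertion on differential
operators, was known in general.

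In Section \ref{sec2} we use Mackey theory, in the spirit of \cite{D1982}, to
reduce to groups whose unipotent radical is a Heisenberg group. The reduction
turns one homogeneous space into a family of them, so we work with families
from the start.

Section \ref{sec3} contains the analytic tools. The main one compares a
representation induced from a parabolic subgroup with the restriction of the
inducing representation to a Levi factor. It supplies lower bounds for
multiplicities without requiring invariant differential operators on $G/H$.

Sections \ref{sec4} and \ref{sec5} treat representations of a reductive group
induced from an oscillator representation of an arbitrary algebraic subgroup.
The first contains the symplectic geometry and the second the multiplicity
estimates. In Section \ref{sec6} we complete the proof of Theorem \ref{main}.

Finally, Section \ref{sec7} applies the theorem to pseudo--Riemannian
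manifolds, to weakly symmetric spaces, and to the real form families of
\cite{WC2018}. It ends with examples that mark the limits of the statement.

\section{Reduction of the Multiplicity Question}\label{sec2}

Recall that $m(\Pi)\leqq m$ just when the commutant of $\Pi$ is a direct sum
of algebras $M_k(L^\infty)$ with $k\leqq m$. Equivalently, the commutant
satisfies the standard polynomial identity of degree $2m$. Thus
$m(\Pi')\leqq m(\Pi)$ whenever the commutant of $\Pi'$ embeds in that of
$\Pi$. Also $m$ is subadditive on direct sums, and for the identity component
$G^0$ we have
\begin{equation}\label{index}
m(\Pi)\leqq m(\Pi|_{G^0})\leqq [G:G^0]\,m(\Pi).
\end{equation}
A semialgebraic set of dimension $k$ will always carry $k$--dimensional
Hausdorff measure.

\begin{definition}\label{fam-def}
A {\bf family} $\cF$ over an algebraic group $G$ consists of a nonempty
semialgebraic set $T$ and, for $t\in T$, an algebraic subgroup $H_t$ with a
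unitary character $\chi_t$. Define $f_t$ and $\Gamma_t$ as in Definition
\ref{wc-def}. We require the following.
\begin{itemize}
\item[(i)] The sets $\{(t,h):h\in H_t\}$ and
$\Sigma=\{(t,\eta):\eta\in\Gamma_t\}$ are semialgebraic, and $\chi_t(h)$ is a
Borel function of $(t,h)$.
\item[(ii)] The $f_t$ take, altogether, only countably many values on the
differentials of algebraic homomorphisms $\C^*\to (H_t)_\C$.
\end{itemize}
Put $\Pi(\cF)=\int_T^\oplus\Ind_{H_t}^G\chi_t\,dt$ and
$Z(\cF)=\bigcup_t G\cdot\Gamma_t$. Let $\rho(\cF)$ be the image on $\gg^*$ of
the Lebesgue measure class under $(g,t,\eta)\mapsto g\eta$, where $g\in G$,
$t\in T$ and $\eta\in\Gamma_t$.

We say that $\cF$ has {\bf type} $(d,z,o)$ if $\dim T+\dim G/H_t=d$ for
almost all $t$, if $\rho(\cF)$ is carried by a semialgebraic set of dimension
$z$ and vanishes on those of smaller dimension, and if $\dim G\cdot\eta=o$
for $\rho(\cF)$--almost all $\eta$. Its {\bf corank} is then
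$c(\cF)=2d-2z+o$.\hfill$\diamondsuit$
\end{definition}

A single pair $(H,\chi)$ is a family. Condition (ii) holds because the
homomorphisms $\C^*\to H_\C$ fall into countably many conjugacy classes. The
differential of $G\times\Gamma\to\gg^*$ at $(1,\eta)$ has image
$\gh_\eta^\perp$, so $z=d+\dim H\cdot\eta$ and
\begin{equation}\label{single}
c=\dim G\cdot\eta-2\dim H\cdot\eta\quad\text{for generic }\eta\in\Gamma .
\end{equation}

Call a family {\em connected} if $G$ is connected, $T$ is a connected Nash
manifold, and $\Sigma$ is a Nash affine subbundle of $T\times\gg^*$. By
analyticity a connected family has a type, $z=\dim Z(\cF)$, and the Zariski
closure of $Z(\cF)$ is irreducible. Given any family, restrict to $G^0$,
decompose along $G^0\backslash G/H_t$, and stratify $T$. This expresses
$\Pi(\cF)|_{G^0}$ as a finite sum of representations $\Pi(\cF_i)$ with
$\cF_i$ connected, and $\rho(\cF)$ as the sum of the $\rho(\cF_i)$. We call
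the $\cF_i$ the {\em pieces} of $\cF$. The family has type $(d,z,o)$ just
when all its pieces do.

We will need uniform bounds. Say that $\cF$ has {\em complexity} at most
$\kappa$ if $G\subset GL(\kappa;\R)$, $T\subset\R^\kappa$, and $G$ and the
two sets in (i) can be described by at most $\kappa$ polynomial conditions of
degree at most $\kappa$. All such sets are fibers of one semialgebraic
family. Quantifier elimination, stratification, and the choice of
semialgebraic sections and orbit representatives can be carried out uniformly
in such a family \cite{BCR1998}. In particular the number and the complexity
of the pieces are bounded in terms of $\kappa$.

\begin{proposition}\label{mackey}
Let $\cF$ be a connected family of type $(d,z,o)$. Then one of the following
holds.
\begin{itemize}
\item[(a)] There are a nonempty semialgebraic set $B$ and families
$\cF_\beta$, $\beta\in B$, such that
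$m(\Pi(\cF))=\operatorname{ess\,sup}_\beta m(\Pi(\cF_\beta))$. Almost all
$\cF_\beta$ have a common type $(d',z',o')$, with $d'<d$ and with corank
$c(\cF)$. Their complexity is bounded in terms of that of $\cF$.
\item[(b)] Some normal unipotent subgroup $N_0$ of $G$ lies in every
$\ker\chi_t$ and has this property. The unipotent radical of $G/N_0$ is
either trivial or a Heisenberg group, possibly of dimension $1$. In the
latter case its center is central in $G/N_0$ and lies in every $H_t/N_0$, and
the $\chi_t$ agree there with one nontrivial character $\psi$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\gn$ be the Lie algebra of the unipotent radical of $G$. Let $\gn_0$ be
the largest ideal of $\gg$ that lies in $\gn$ and in every
$\ker f_t\subset\gh_t$. Consider the ideals $\ga$ of $\gg$ with
$\gn_0\subset\ga\subset\gn$ and $[\ga,\ga]\subset\gn_0$. Write $Z=Z(\cF)$.

Suppose that $Z|_\ga$ is a single point $\beta$ for each such $\ga$. Then
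$\ga\subset\gh_t$ and $f_t|_\ga=\beta$ for all $t$, and $\beta$ is
$G$--invariant. So $\ker\beta=\gn_0$, and $\ga/\gn_0$ is central of dimension
at most $1$. A nilpotent Lie algebra whose characteristic abelian ideals have
dimension at most $1$ is zero or Heisenberg \cite[4.6.2]{Di1977}. This gives
(b).

Otherwise choose $\ga$ with $s=\dim Z|_\ga>0$, and let $b$ be the generic
dimension of the $G$--orbits in $Z|_\ga$. Put $A=\exp\ga$. If $\eta\in\gg^*$
vanishes on $\gn_0$ and $\xi=\eta|_\ga$, then
$(\exp X)\eta=\eta-\xi([X,\cdot\,])$ for $X\in\ga$. Therefore
\begin{equation}\label{A-orbit}
A\cdot\eta=\eta+\gg_\xi^\perp\quad\text{and}\quad
\dim G\cdot\eta=2\dim G\cdot\xi+\dim G_\xi\cdot(\eta|_{\gg_\xi}).
\end{equation}

{\em Step 1.} Fix $t$ and drop it from the notation. Let
$\Xi=\Gamma|_\ga$, the set of $\xi\in\ga^*$ that agree with $f$ on
$\ga\cap\gh$. The Fourier transform along the vector group $A/(A\cap H)$
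realizes $\Ind_H^{HA}\chi$ on $L^2(\Xi)$. There $A$ acts by multiplication
operators, and $H$ acts by $\chi$ times its natural unitary action.
Decomposing $\Xi$ into $H$--orbits, we get
$$
\Ind_H^G\chi\cong\int^\oplus_{\Xi/H}\Ind_{H_\xi A}^G\chi_\xi\,,\qquad
\chi_\xi(h\exp X)=\chi(h)e^{\sqrt{-1}\,\xi(X)} .
$$
Now let $t$ vary. Discard the null set of $(t,\xi)$ at which $\dim\Xi_t$ or
$\dim H_t\cdot\xi$ is not generic, and let $T'$ be a semialgebraic set of
representatives for the remaining orbits. These orbits all have the same
dimension, so the quotient measure class is that of $T'$. We obtain a family
$\cF'$ over $G$ with $\Pi(\cF')\cong\Pi(\cF)$. It satisfies (ii) because
every torus of $(H_\xi A)_\C$ is conjugate in that group to a torus of
$(H_\xi)_\C$.

Since $\dim T'=\dim T+\dim A/(A\cap H)-\dim H/H_\xi$ and
$A\cap H\subset H_\xi$, the number $d$ is unchanged. The set
$\{\eta\in\Gamma:\eta|_\ga=\xi\}$ is a coset of $(\gh+\ga)^\perp$, and
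$(\gh+\ga)\cap\gg_\xi=\gh_\xi+\ga$. By (\ref{A-orbit}), the action of $A$ on
that coset is a surjective affine map onto the affine space attached to
$(H_\xi A,\chi_\xi)$. Hence $\rho(\cF')=\rho(\cF)$.

{\em Step 2.} Let $B$ be a semialgebraic set of representatives for the
$b$--dimensional $G$--orbits in $Z|_\ga$, so $\dim B=s-b$. Discard a null
subset of $T'$ and conjugate each member of $\cF'$, semialgebraically in the
parameter, so that its $\xi$ lies in $B$. This defines a map $T'\to B$. As
$G\times\Sigma\to\ga^*$ is analytic of generic rank $s$, lower dimensional
subsets of $B$ have null preimage. So $T'\to B$ is a submersion off a null
set.

The fiber over $\beta$ parametrizes a family $\cF_\beta$ over the stabilizer
$G_\beta$, and
$$
\Pi(\cF)\cong\int_B^\oplus\Ind_{G_\beta}^G\Pi(\cF_\beta)\,d\beta .
$$
The group $A$ acts on $\Pi(\cF_\beta)$ by the character attached to $\beta$.
By Mackey's imprimitivity theorem, the commutant of $\Pi(\cF)$ is the direct
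integral of the commutants of the $\Pi(\cF_\beta)$. This gives the formula
for $m$. We have used only the uniform constructions listed above, so the
complexity is bounded as asserted.

{\em Step 3.} We claim that almost every $\cF_\beta$ has type
$$
(d',z',o')=(d-s,\ z-s-b,\ o-2b).
$$
Then $d'<d$ and $2d'-2z'+o'=2d-2z+o$, which proves (a).

The parameter set loses $s-b$ dimensions and the group loses $b$, so
$d'=d-s$. By Step 1, $\rho(\cF)$ is obtained by pulling $\rho(\cF_\beta)$
back along $\gg^*\to\gg_\beta^*$, moving it by $G$, and integrating over $B$.
So $o'=o-2b$ by (\ref{A-orbit}).

For almost all $\beta$ the fiber of $Z$ over $\beta$ has dimension at most
$z-s$. It is a union of cosets of $\gg_\beta^\perp$, so
$\dim Z(\cF_\beta)\leqq z-s-b$. Let $Z_\beta$ be the union of the sets
$Z(\cF_{\beta,i})$ over those pieces for which this dimension is smaller than
$z-s-b$. It is $G_\beta^0$--invariant and depends semialgebraically on
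$\beta$. The preimages of the $Z_\beta$ in $\gg^*$ sweep out, under $G$, a
set of dimension less than
$$
(s-b)+b+b+(z-s-b)=z .
$$
That set is $\rho(\cF)$--null. So for almost all $\beta$ there are no such
pieces, and the claim follows.
\end{proof}

\section{Reductive Groups: Preliminaries}\label{sec3}

We need three tools. The first and third give lower bounds for
multiplicities, and the second gives upper bounds.
\medskip

\centerline{\bf A Wronskian Identity}

Kitagawa \cite{Ki2021} used consequences of the Cayley--Hamilton theorem to
pass from bounded multiplicities to Poisson commutativity. We use the
following form of that idea.

\begin{lemma}\label{wronski}
Let $\tau$ be a unitary representation and $\cE$ a dense invariant subspace.
Let $\cD$ be an algebra of operators on $\cE$ that commute with $\tau$ and
have formal adjoints on $\cE$. Suppose that $\cD$ has a filtration, indexed
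by the nonnegative integers, such that $\Gr\cD$ is a commutative domain. Let
$e$ be a central projection of the commutant with $e\delta=\delta$ for some
nonzero $\delta\in\cD$. If the restriction of $\tau$ to the range of $e$ has
bounded multiplicities, then $\cD$ is commutative.
\end{lemma}

\begin{proof}
Let $m$ be the bound, and put
$$
w(a,b)=\sum_{\pi\in S_m}\sgn(\pi)\,(\ad b)(a^{\pi(1)})\cdot
(\ad b)^2(a^{\pi(2)})\cdots(\ad b)^m(a^{\pi(m)}).
$$
This is an alternating multilinear function of $a,a^2,\dots,a^m$ that
vanishes if one argument is replaced by $1$. By the Cayley--Hamilton theorem
it is zero on $k\times k$ matrices over any commutative ring, for $k\leqq m$.

The closed densely defined operators affiliated with the commutant, on the
range of $e$, form a product of such matrix algebras over rings of measurable
functions. None of them has a proper closed affiliated extension, so
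$a\mapsto\overline{a}e$ is a homomorphism of $\cD$ into that product. Thus
$e\,w(a,b)=0$ on $\cE$. It follows that
$\delta\, w(a,b)=\overline{\delta}e\,w(a,b)=0$. As $\cD$ is a domain,
$w(a,b)=0$ for all $a,b\in\cD$.

Suppose that $b$ is not central. Choose $a$ so that $k=\deg[b,a]-\deg a$ is
as large as possible. Then $\ad b$ induces a derivation $\partial$ of degree
$k$ on $\Gr\cD$, and $\partial\alpha\ne0$ for the symbol $\alpha$ of $a$. The
symbol of $w(a,b)$ in degree $(k+\deg a)m(m+1)/2$ is the Wronskian
$$
\det\bigl(\partial^i(\alpha^j)\bigr)_{1\leqq i,j\leqq m}
=1!\,2!\cdots m!\,(\partial\alpha)^{m(m+1)/2}\ne0 .
$$
That is a contradiction.
\end{proof}
\medskip

\centerline{\bf Holonomic Systems}

Write $\cW_k$ for the algebra of polynomial differential operators on $\R^k$,
with the Bernstein filtration. The next lemma is due to Aizenbud, Gourevitch
and Minchenko, following Bernstein.

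\begin{lemma}\label{holo}
{\rm (\cite[Section 3]{AGM2016})} Let $I\subset\cW_k$ be a left ideal
generated by elements of degree at most $\kappa$, such that $\cW_k/I$ is
holonomic. Then the dimension of the space of tempered distributions killed
by $I$ is bounded in terms of $k$ and $\kappa$.
\end{lemma}

Indeed they bound this dimension by the multiplicity of $\cW_k/I$. By generic
freeness and Noetherian induction on the space of generators, only finitely
many Hilbert functions occur.
\medskip

\centerline{\bf Wave Operators}

Let $R$ be a connected finite cover of a reductive algebraic group and
$Q=L\ltimes U$ a parabolic subgroup. Let $w_R$ be the order of the Weyl group
of $\gr_\C$. Write $\cZ(\gr)$ and $\cZ(\gl)$ for the centers of the
enveloping algebras. The construction below is modeled on the Bernstein maps
for spherical varieties (\cite{SV2017}, \cite{DKKS2021}), but it assumes no
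sphericity or admissibility.

\begin{proposition}\label{wave}
Let $\tau$ be a unitary representation of $Q$ and $\Pi=\Ind_Q^R\tau$. Suppose
that the annihilator $\gp$ of $\tau|_L$ in $\cZ(\gl)$ is prime. Then there is
$\delta\in\cZ(\gl)\setminus\gp$ such that the part $\tau_\delta$ of $\tau|_L$
orthogonal to the kernel of $\delta$ satisfies
$$
m(\tau_\delta)\leqq w_R\,m(\Pi).
$$
Further, there is a nonzero unitary representation $\Pi^\flat$ of $R$,
depending only on $Q$, $L$ and the equivalence class of $\tau|_L$, that
embeds in the sum of $w_R$ copies of $\Pi$.
\end{proposition}

\begin{proof}
Choose $Y\in\gl$, fixed by $L$, such that $\ad Y$ is diagonalizable on $\gu$
with positive eigenvalues. Put $a_t=\exp tY$ and
$\tau_t(x)=\tau(a_t^{-1}xa_t)$, and let $\tau_\infty$ be $\tau|_L$ extended
trivially over $U$. Let $K$ be a maximal compact subgroup with
$K\cap Q\subset L$. The representations $\Pi_t=\Ind_Q^R\tau_t$,
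$0\leqq t\leqq\infty$, all act on one space $\cH$ of functions on $K$. If
$S_t$ denotes the pointwise action of $\tau(a_t)$, then
$\Pi(g)S_t=S_t\Pi_t(g)$. Also $\Pi_t(g)\to\Pi_\infty(g)$ strongly as
$t\to\infty$.

Let $\cE\subset\cH$ consist of the smooth functions with values in the
$Q$--smooth vectors of $\tau$. On $\cE$, an element of $\gr$ acts under
$\Pi_t$ by a first order operator whose coefficients depend on $t$ only
through the $d\tau(\Ad(a_t^{-1})X)$, $X\in\gq$. So for some $\varepsilon>0$,
\begin{equation}\label{decay}
\|\Pi_t(z)\varphi-\Pi_\infty(z)\varphi\|=O(e^{-\varepsilon t})
\quad\text{for } z\in\cU(\gr),\ \varphi\in\cE .
\end{equation}

For $z\in\cZ(\gr)$, $\Pi_\infty(z)$ is the pointwise action of its
Harish-Chandra image $\gamma(z)\in\cZ(\gl)$. The element $Y$ is integral over
$\gamma(\cZ(\gr))$ of degree at most $w_R$. Work in the domain $\cZ(\gl)/\gp$,
take the minimal polynomial of $Y$ over the fraction field of the image of
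$\cZ(\gr)$, and clear denominators. We get $q(x)=\sum_{i=0}^n z_ix^i$ with
$z_i\in\cZ(\gr)$ and $n\leqq w_R$, such that $\sum\gamma(z_i)Y^i\in\gp$. Let
$\delta_0$ be the product of $z_n$ and the discriminant of $q$. The minimal
polynomial is separable, so $\delta=\gamma(\delta_0)$ is not in $\gp$. By
(\ref{decay}),
\begin{equation}\label{ode}
\sum_i\Pi(z_i)\frac{d^i}{dt^i}S_t\varphi
=S_t\sum_i\Pi_t(z_i)\,d\tau(Y)^i\varphi=O(e^{-\varepsilon t})
\quad\text{for }\varphi\in\cE .
\end{equation}

Fix hermitian generators of $\cZ(\gr)$. Let $P_t$ be their joint spectral
measure in $\Pi_t$, and put $P=P_0$. Elements of $\cZ(\gr)$ become polynomial
functions on the Euclidean space that carries these measures. Let $O$ be a
bounded open set whose closure $C$ lies in $\{\delta_0\ne0\}$. On $C$ label
the roots $\theta_1,\dots,\theta_n$ of $q$ as Borel functions. They are
bounded, and so are $z_n^{-1}$ and the $(\theta_i-\theta_j)^{-1}$. By means
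of $P$ we view them as normal operators on $P(C)\cH$ that commute with $\Pi$.
For $\varphi\in\cE$ put
$$
F_j(t)=\prod_{i\ne j}(\theta_j-\theta_i)^{-1}
\Bigl(\frac{d}{dt}-\theta_i\Bigr)P(C)S_t\varphi .
$$
The $F_j$ are bounded, and their sum is $P(C)S_t\varphi$ by Lagrange
interpolation. By (\ref{ode}), $E_j=F_j'-\theta_jF_j$ is
$O(e^{-\varepsilon t})$. For all $t,u\geqq0$,
$$
F_j(t)=e^{(t-u)\theta_j}F_j(u)+\int_u^te^{(t-x)\theta_j}E_j(x)\,dx .
$$
Split $P(C)\cH$ according to the sign of $\Re\theta_j$. Where it is negative,
take $u=0$; dominated convergence gives $F_j(t)\to0$. Where it is positive,
let $u\to\infty$. The first term tends weakly to $0$, so
$\|F_j(t)\|\leqq\int_t^\infty\|E_j\|\to0$. Where it is zero,
$e^{-t\theta_j}F_j(t)$ converges to a limit $\Omega_j\varphi$. Thus
\begin{equation}\label{asymp}
\Bigl\|P(C)S_t\varphi-\sum_je^{t\theta_j}\Omega_j\varphi\Bigr\|\to0 .
\end{equation}
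The $\theta_j$ are distinct, so the cross terms disappear on averaging:
\begin{equation}\label{mean}
\sum_j\|\Omega_j\varphi\|^2
=\lim_{u\to\infty}\frac1u\int_0^u\|P(C)S_t\varphi\|^2\,dt .
\end{equation}
Hence $\Omega=(\Omega_j)$ extends to a contraction $\cH\to\cH^n$, and
(\ref{asymp}) and (\ref{mean}) hold on all of $\cH$. Since
$\Pi(g)S_t\varphi-S_t\Pi_\infty(g)\varphi\to0$, the same averaging gives
$\Pi(g)\Omega_j=\Omega_j\Pi_\infty(g)$.

The space $\cE$ is a dense $\Pi_\infty$--invariant space of smooth vectors.
So it is a core for the generators of $\cZ(\gr)$ in $\Pi_\infty$
\cite{P1972}, and (\ref{decay}) implies strong resolvent convergence. Thus
$\int h\,dP_t\to\int h\,dP_\infty$ strongly for $h\in C_c(O)$. It follows
that
$$
\liminf\|P(C)S_t\varphi\|=\liminf\|P_t(C)\varphi\|
\geqq\|P_\infty(O)\varphi\| .
$$
By (\ref{mean}), $\Omega$ embeds $P_\infty(O)\cH$ isometrically into $n$
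copies of $\Pi$.

As $O$ exhausts $\{\delta_0\ne0\}$, the central projections $P_\infty(O)$
increase to the projection onto $\Ind_Q^R\tau_\delta\ne0$. So this
representation has multiplicities at most $n\,m(\Pi)$, and the commutant of
$\tau_\delta$ embeds in its commutant. For $\Pi^\flat$ take a nonzero
$P_\infty(O)\cH$. The choices of $Y$, $q$ and $O$ involve only $Q$, $L$ and
$\tau|_L$.
\end{proof}

\section{Reductive Groups: Moment Maps}\label{sec4}

In this section groups and varieties are complex. Let $R$ be connected and
reductive, and identify $\gr$ with $\gr^*$ by an invariant form. Let $M$ be
an irreducible symplectic $R$--variety with equivariant moment map $\mu$. The
generic orbit in $M$ has dimension $z(M)=\dim\mu(M)$. Let $o(M)$ be the
generic orbit dimension in $\mu(M)$. Let $I(M)$ be the closure of the image
of $M$ in $\gr^*\git R$, and put $r(M)=\dim I(M)$. The fibers of
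$\gr^*\to\gr^*\git R$ contain finitely many orbits, so $z=o+r$. The
{\em corank}
\begin{equation}\label{corank}
c(M)=\dim M-2z(M)+o(M)=\dim M-z(M)-r(M)
\end{equation}
is the rank of the symplectic form on the orthogonal of a generic orbit. So
$c(M)\geqq0$, with equality just when the generic orbits are coisotropic.

We use two facts from \cite[3.3.7 and 1.3.30]{ChG1997}. If $\gb$ is a Borel
subalgebra and $\xi\in\gr^*$ vanishes on $[\gb,\gb]$, then
$R\cdot\xi\cap(\xi+\gb^\perp)$ is Lagrangian in $R\cdot\xi$. And subvarieties
of isotropic varieties are isotropic.

Let an algebraic subgroup $H\subset R$ act on $V=\C^{2n}$ by affine
symplectic transformations, with equivariant moment map $\nu:V\to\gh^*$. The
reduction of $T^*R\times V$ by $H$ is
$$
M_R(\nu)=R\times_H\{(\xi,v)\in\gr^*\times V:\xi|_\gh=\nu(v)\},\qquad
\mu[g,\xi,v]=g\xi .
$$
It has dimension $2\dim R/H+2n$.

Take a Levi decomposition $H=S\ltimes U_H$. By \cite{BT1971} there is a
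parabolic subgroup $Q=L\ltimes U$ with $S\subset L$ and $U_H\subset U$.
Choose the origin of $V$ fixed by $S$, and split $\nu=\nu_2+\nu_1+\nu_0$ by
degree. Then $\nu_2$ is the moment map of the linear part of the action, and
$\nu|_\gs=\nu_2|_\gs+f$ with $f\in(\gs^*)^S$.

Let $\gu^i$ be the descending central series of $\gu$. Choose $S$--stable
complements $\gm_i$ to $(\gu^i\cap\gu_H)+\gu^{i+1}$ in $\gu^i$, and put
$\gm=\bigoplus\gm_i$. Then
\begin{equation}\label{coords}
L\times\gm\times U_H\to Q,\qquad
(l,x,u)\mapsto l\exp(x_1)\exp(x_2)\cdots u
\end{equation}
is an isomorphism of varieties. Let $V'=T^*\gm\times V$, a symplectic
$S$--module with quadratic moment map $\nu'$, and put
$$
X_f=L\times_S\{(\xi,v)\in\gl^*\times V':\xi|_\gs=\nu'(v)+f\}.
$$
Define $M_Q(\nu)$ as we defined $M_R(\nu)$, with moment map $\mu_Q$. Reduce
first by $U_H$ in the coordinates (\ref{coords}), and then by $S$. This shows
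that $M_Q(\nu)\cong X_f$ as Hamiltonian $L$--varieties. In the same way
$M_Q(\nu_2)\cong X_0$. Reduction in stages also gives
\begin{equation}\label{stages}
M_R(\nu)=R\times_Q\{(\xi,x)\in\gr^*\times M_Q(\nu):\xi|_\gq=\mu_Q(x)\}.
\end{equation}
An $S$--stable splitting $\gl^*=\gs^*\oplus\gs^\perp$ identifies every $X_f$
with the affine variety $L\times_S(\gs^\perp\times V')$. The scaling
$(\xi,v)\mapsto(t^2\xi,tv)$ carries $X_f$ to $X_{t^2f}$. It multiplies both
the symplectic form and the moment map by $t^2$.

The next lemma is close to results of Losev \cite{Lo2009} on affine
Hamiltonian varieties. We give a direct proof.

\begin{lemma}\label{affine}
Suppose that $\C[X_0]^L$ is Poisson commutative. Then
$\dim\mu^{-1}(\gb_L^\perp)\leqq\frac12\dim X_0$ for every Borel subalgebra
$\gb_L$ of $\gl$.
\end{lemma}

\begin{proof}
Let $x\in X_0$ have closed orbit and nilpotent $\mu(x)$. Let $F$ be an
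invariant, homogeneous of degree $k>0$ for the scaling. Its Hamiltonian
vector at $x$ is fixed by $L_x$ and is annihilated by the differentials of
all invariants. By Luna's slice theorem \cite{Lu1973} it is tangent to the
orbit, say equal to $A\cdot x$ with $A\in\gl$. So
$dF_x=\langle A,d\mu_x\rangle$. As $F$ Poisson commutes with $\mu$, the
element $A$ centralizes $\mu(x)$. Evaluating on the generator of the scaling,
we find $kF(x)=2\langle A,\mu(x)\rangle$. This is zero, because a nilpotent
element is orthogonal to its centralizer.

Passing to closed orbits, we see that every such $F$ vanishes wherever $\mu$
is nilpotent. Now $\C[X_0]^L=\C[\gs^\perp\times V']^S$. By the
Hilbert--Mumford criterion, the points with nilpotent moment lie in finitely
many sets $L\cdot E$. Here $E\subset\gs^\perp\times V'$ is the positive
weight space of a one parameter subgroup of $S$. That subgroup contracts $E$
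to a point, so $E$ is isotropic. Also $\mu(E)$ has positive weights, so it
lies in the annihilator of a Borel subalgebra.

Let $\cO$ be a nilpotent orbit. Give $X_0\times\cO$ the difference of the two
symplectic forms, so that the graph of $\mu$ over $\cO$ is the zero fiber of
the diagonal moment map. The directions of the $L$--orbits are null on that
graph. On $E\cap\mu^{-1}(\cO)$ both forms vanish, by the facts quoted above.
So the graph is isotropic, and the fibers of $\mu$ over $\cO$ have dimension
at most $\frac12(\dim X_0-\dim\cO)$. Since
$\dim\cO\cap\gb_L^\perp=\frac12\dim\cO$ and there are finitely many $\cO$,
the lemma follows.
\end{proof}

\begin{proposition}\label{geom}
The following are equivalent.
\begin{itemize}
\item[(1)] $c(M_R(\nu))=0$.
\item[(2)] $\C[X_0]^L$ is Poisson commutative.
\item[(3)] For a Borel subalgebra $\gb\subset\gr$, the subvariety
$\mu^{-1}(\gb^\perp)$ of $M_R(\nu_2)$ has dimension at most $\dim R/H+n$.
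\end{itemize}
When they hold, $I(M_R(\nu))$ depends only on $L$, $S$, $V'$ and $f$.
\end{proposition}

\begin{proof}
(1) $\Rightarrow$ (2). Let $\lambda\in\gq^*$ be the trace of the adjoint
action on $\gu$, and put $M_t=M_R(\nu+t\lambda|_\gh)$. We first compute
$c(M_t)$ for generic $t$. The twist leaves the symplectic variety
$M_Q(\nu)=X_f$ unchanged, and adds $t\lambda$ to its moment map.

Let $U^-$ be opposite to $U$, and let $M_t'$ be the part of $M_t$ over
$U^-Q/Q$. By (\ref{stages}), $M_t'\cong T^*U^-\times X_f$. So $X_f$ is the
reduction $(M_t'\cap\mu^{-1}(\gl+\gu^-))/U^-$. Let $\gl'$ consist of the
elements of $\gl$ that act invertibly on $\gu+\gu^-$. For generic $t$ the
twisted moment map takes a dense open subset of $X_f$ into $\gl'$. The
adjoint action gives an isomorphism $U^-\times\gl'\to\gl'+\gu^-$. So that
open subset is isomorphic, as a Hamiltonian $L$--variety, to
$J=M_t'\cap\mu^{-1}(\gl')$.

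At $y\in J$ the space $(\gu+\gu^-)\cdot y$ is symplectic and is the
orthogonal complement of $T_yJ$. Hence $R\cdot J$ is dense, and the
orthogonal of $\gr\cdot y$ equals the orthogonal of $\gl\cdot y$ in $T_yJ$.
Let $p:\gl^*\git L\to\gr^*\git R$ be the natural finite map. We have shown
that
\begin{equation}\label{generic-t}
c(M_t)=c(X_f)\quad\text{and}\quad I(M_t)=p\bigl(I(X_f)+t\lambda\bigr)
\quad\text{for generic }t .
\end{equation}

The $M_t$ form a smooth family with irreducible total space. The numbers
$z(M_t)$ and $r(M_t)$ are maximal ranks of differentials, so they are lower
semicontinuous in $t$. By (\ref{corank}), $c(M_0)\geqq c(M_t)\geqq0$ for
generic $t$. So (1) forces $c(X_f)=0$ and $r(M_0)=r(M_t)=r(X_f)$. Since $p$
is finite, (\ref{generic-t}) gives $I(M_0)\subset p(I(X_f))$ in the limit.
These irreducible varieties have the same dimension, so they are equal. That
proves the last assertion of the proposition.

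As $c(X_f)=0$, the invariants on $X_f$ Poisson commute. By scaling, the same
holds on $X_{t^2f}$ for all $t\ne0$. The bracket on
$\C[\gs^\perp\times V']^S$ depends continuously on $t$, and (2) follows.

(2) $\Rightarrow$ (3). Use (\ref{stages}) for $\nu_2$ to project
$\mu^{-1}(\gb^\perp)$ to $R/Q$. The Borel subgroup has finitely many orbits
there. Each contains a point $gQ$ such that $\gb'=\Ad(g^{-1})\gb$ contains a
Borel subalgebra $\gb_L$ of $\gl$. The fiber over $gQ$ consists of the
$(\xi,x)$ with $\xi|_\gq=\mu_Q(x)$ and $\xi|_{\gb'}=0$. By Lemma
\ref{affine}, $x$ lies in a set of dimension at most $\frac12\dim X_0$. Given
$x$, the form $\xi$ lies in a coset of $(\gq+\gb')^\perp$, whose dimension is
the codimension of the orbit. So the total dimension is at most
$\dim R/Q+\frac12\dim X_0=\dim R/H+n$.

(3) $\Rightarrow$ (1). Let $\xi_0$ vanish on $[\gb,\gb]$. The preimage of
$\mu^{-1}(\xi_0+\gb^\perp)\subset M_R(\nu)$ in $R\times\gr^*\times V$ is the
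member $t=1$ of the family
$$
(g\xi)|_\gb=t^2\xi_0|_\gb\,,\qquad \xi|_\gh=\nu_2(v)+t\nu_1(v)+t^2\nu_0\,.
$$
Under the scaling, each of its irreducible components has a nonempty limit at
$t=0$, necessarily of the same dimension. So (3) gives
$\dim\mu^{-1}(\xi_0+\gb^\perp)\leqq\frac12\dim M$ for $M=M_R(\nu)$. Choose
$\xi_0$ in a generic orbit of $\mu(M)$. That orbit meets $\xi_0+\gb^\perp$ in
dimension $o/2$, and the fibers of $\mu$ over it have dimension at least
$\dim M-z$. So $\dim M-z+o/2\leqq\frac12\dim M$, which says $c(M)\leqq0$.
\end{proof}

\section{Reductive Groups: Multiplicities}\label{sec5}

We return to real groups.

\begin{definition}\label{osc-def}
Let $R$ be a connected cover, of degree at most $2$, of a reductive algebraic
group. Let $H$ be the preimage of an algebraic subgroup that acts
algebraically on $V=\R^{2n}$ by affine symplectic transformations. An
{\bf oscillator representation} of $H$ is a unitary representation $\sigma$
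on $L^2(\R^n)$ that agrees, up to scalars, with the pullback of the
projective Schr\"odinger--Weil representation of the affine symplectic
group.\hfill$\diamondsuit$
\end{definition}

Such a $\sigma$ acts smoothly on the Schwartz space $\cS(\R^n)$. The operator
$d\sigma(X)$ has Weyl symbol $\sqrt{-1}\langle\nu,X\rangle$, where
$\nu:V\to\gh^*$ is an equivariant moment map. We apply Section \ref{sec4} to
the complex Zariski closures, and write $M(\sigma)$ for $M_R(\nu)$. The
choices made there can all be made over $\R$. We now write $Q$, $L$ and $S$
for the corresponding subgroups of $R$.

Let $\tau=\Ind_H^Q\sigma$. The coordinates (\ref{coords}) give
\begin{equation}\label{levi}
\tau|_L\cong\Ind_S^L\sigma',\qquad \sigma'=L^2(\gm)\otimes\sigma|_S\,.
\end{equation}
Here $\sigma'$ implements the linear action of $S$ on $V'$.

\begin{theorem}\label{reductive}
Let $\sigma$ be an oscillator representation of $H$ and $\Pi=\Ind_H^R\sigma$.
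\begin{itemize}
\item[(a)] If $c(M(\sigma))=0$, then $m(\Pi)$ is bounded in terms of $\dim R$
and $n$.
\item[(b)] If $m(\Pi)<\infty$, then $c(M(\sigma))=0$.
\item[(c)] In all cases, some nonzero representation $\Pi^\flat$ that depends
only on $Q$, $L$, $S$ and the class of $\sigma'$ embeds in $w_R$ copies of
$\Pi$.
\end{itemize}
\end{theorem}

\begin{proof}
(a) We follow the approach of \cite{AGM2016}, which bounds multiplicities by
solutions of holonomic systems. Let $\cS=C_c^\infty(R,\cS(\R^n))$.
Integration over $H$ maps this nuclear space continuously and equivariantly
onto a dense subspace of $\Pi$. The map kills the images of the operators
\begin{equation}\label{right-eq}
X^{\rm right}+d\sigma(X)+\epsilon(X),\qquad X\in\gh ,
\end{equation}
where $X^{\rm right}$ is differentiation on the right and the scalar
$\epsilon(X)$ comes from the modular function. By the Gelfand--Kostyuchenko
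theorem \cite[Section 1]{B1988}, the map is defined pointwise on the direct
integral decomposition, with dense image in almost every fiber. So for almost
all $\pi$ the multiplicity of $\pi$ is at most $\dim J_\pi$. Here $J_\pi$ is
the space of continuous $R$--maps $\cS\to\pi^\infty$ that kill the images of
(\ref{right-eq}).

Take an Iwasawa decomposition $R=A_RN_RK$. The Casselman subrepresentation
theorem and the Casselman--Wallach theorem \cite[Chapter 11]{Wa1992} embed
$\pi^\infty$ continuously in a smooth principal series. Evaluate at $1$ and
apply an extreme weight functional. This gives a nonzero continuous
functional $\ell$ on $\pi^\infty$ that is an eigenvector for a Borel
subalgebra $\gb\supset\ga_R+\gn_R$ of $\gr_\C$.

A nonzero $\alpha\in J_\pi$ has dense image, so
$\alpha\mapsto\Theta=\ell\circ\alpha$ is injective. Each $\Theta$ is a
distribution on $R\times\R^n$, tempered in the second variable. It satisfies
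the equations transposed to (\ref{right-eq}), and it is a left
$\gb$--eigenvector for the character of $\ell$.

This system is holonomic on $R_\C\times\C^n$. To see that, filter the
differential operators by giving degree $0$ to functions on $R_\C$, degree
$2$ to vector fields on $R_\C$, and degree $1$ to the generators of $\cW_n$.
The associated graded ring is $\C[T^*R_\C\times V_\C]$. Up to rescaling
$\xi$, the symbols of our equations are
$$
(g\xi)|_\gb=0,\qquad \xi|_\gh=\nu_2(v).
$$
By Proposition \ref{geom}(3) they define a set of dimension at most
$\dim R+n$. For a filtered ring whose associated graded ring is commutative,
regular and of pure dimension, the codimension of the characteristic variety
of a finitely generated module equals the grade of the module
\cite[Appendix D]{HTT2008}. So that codimension is the same for the order
filtration, and the system is holonomic.

As $\Theta$ transforms by a character of $A_RN_R$, it is determined by its
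restriction to any neighborhood of $K\times\R^n$. Embed $R_\C$ as a closed
subvariety of a space of matrices. Cover the image of $K$ by finitely many
small balls $\{p>0\}$ over which the covering is trivial. Restrict $\Theta$
to one sheet over one ball, and push it forward by
$(g,y)\mapsto(g,1/p(g),y)$. The sheet is relatively compact, so the result is
a tempered distribution on a Euclidean space.

It solves the direct image of our system under a closed embedding of
$\{p\ne0\}\times\C^n$. That direct image is holonomic and cyclic. Its
relations are the equations of the subvariety and lifts of our equations, so
their degrees are bounded in terms of $R$ and $n$. Lemma \ref{holo} now
bounds $\dim J_\pi$ in terms of $R$ and $n$. Up to isomorphism there are only
finitely many $R$ of a given dimension, and (a) follows.

(b) and (c). Let $\cW$ be the Weyl algebra of $V'$. In (\ref{levi}), let
$\cE$ be the space of smooth Schwartz--valued sections with compact support
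modulo $S$. Let $I$ be the left ideal of $\cU(\gl)\otimes\cW$ generated by
the $X\otimes1+1\otimes d\sigma'(X)$ with $X\in\gs$, and put
$$
\cD=\bigl((\cU(\gl)\otimes\cW)/I\bigr)^S .
$$
This algebra acts on $\cE$ by $L$--invariant differential operators, and
these have formal adjoints. Give $\gl$ degree $2$ and $V'$ degree $1$. By the
Poincar\'e--Birkhoff--Witt theorem the action is faithful, and the quotient
by $I$ has associated graded space $\C[\gs^\perp\times V']$. Since $S$ is
reductive, $\Gr\cD=\C[X_0]^L$. The commutator induces a nonzero multiple of
the Poisson bracket.

In particular $\cD$ is a domain. As $\cZ(\gl)$ acts through $\cD$, its
annihilator is prime, and Proposition \ref{wave} applies to
$\Pi=\Ind_Q^R\tau$. That gives (c). If $m(\Pi)<\infty$, it also gives
$m(\tau_\delta)<\infty$ with $\delta\ne0$ in $\cD$. Apply Lemma \ref{wronski}
to the projection onto $\tau_\delta$. We see that $\cD$ is commutative. So
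$\C[X_0]^L$ is Poisson commutative, and (b) follows from Proposition
\ref{geom}.
\end{proof}

\section{General Algebraic Groups}\label{sec6}

We now take up case (b) of Proposition \ref{mackey}. After dividing by $N_0$
we have $G=N\rtimes R$ with $R$ connected and reductive. Suppose that
$N\ne1$. Then $N=\exp(W)Z_N$, where $Z_N$ is the center and $W$ is a
symplectic $R$--module. The Schr\"odinger representation with central
character $\psi$ extends to the Weil representation $\omega$ of
$N\rtimes\widetilde R$, where $\widetilde R$ is a connected cover of degree
at most $2$. Tildes will denote preimages in this cover.

Let $\mu_W:W\to\gg^*$ be the moment map of $\omega$. The map
$(w,\xi)\mapsto\mu_W(w)+\xi$ identifies $W\times\gr^*$ with the set of forms
that restrict to $d\psi/\sqrt{-1}$ on the center of $\gn$. The coadjoint
orbits there are the sets $W\times\cO$, with $\cO$ an orbit of $R$.

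\begin{lemma}\label{heis}
Let $H\supset Z_N$ be an algebraic subgroup of $G$ and $\chi$ a unitary
character that extends $\psi$. Let $H^\flat\subset\widetilde R$ be the
preimage of the projection of $H$ to $R$. There is an oscillator
representation $\sigma$ of $H^\flat$ such that
$$
\Ind_H^G\chi\cong\omega\otimes\Ind_{H^\flat}^{\widetilde R}\sigma
\quad\text{and}\quad 2\dim G/H=\dim M(\sigma)+\dim W .
$$
Further $G\cdot\Gamma=W\times Z'$, where $Z'$ is Zariski dense in
$\mu(M(\sigma))$.
\end{lemma}

\begin{proof}
We have $H\cap N=\exp(E)Z_N$, and $E$ is isotropic because $\psi\ne1$. After
conjugating by $N$ we may assume that $\chi=1$ on $\exp E$. Then $H$
normalizes $\exp E$. So $H\subset N_1\rtimes P$, where
$N_1=\exp(E^\perp)Z_N$ and $P$ is the stabilizer of $E$ in $R$.

The group $N_1\rtimes P$ acts on $V=E^\perp/E$ by affine symplectic
transformations. In the mixed model, the restriction of $\omega$ to
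$N\rtimes\widetilde P$ is induced from a representation $\omega_1$ of
$N_1\rtimes\widetilde P$. Here $\omega_1$ is trivial on $\exp E$, and it is
the Schr\"odinger--Weil representation for $V$ twisted by a character of
finite order. Put $\sigma=\chi\otimes\overline{\omega_1}$ on $\widetilde H$.
It is trivial on $H\cap N$, so it is an oscillator representation of
$H^\flat$.

The canonical pairing on $\omega_1\otimes\sigma$ transforms under $H$ by
$\chi$, and $HN_1/H\cong V$. By the orthogonality relations for the
Heisenberg group of $V$, matrix coefficients give a unitary equivalence of
$\omega_1\otimes\sigma$ with $\Ind_H^{HN_1}\chi$. Inducing to $HN$ gives
$\omega\otimes\sigma$, and inducing to $G$ gives the first formula. The
second follows from $\dim V=\dim W-2\dim E$.

Finally, suppose that $\mu_W(w)+\xi$ lies in $\Gamma$. Restriction to $E$
forces $w\in E^\perp$. For such $w$, the form $\mu_W(w)|_\gh$ is the moment
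map of $\omega_1$ at the image of $w$ in $V$. So the $\xi$ that occur are
exactly those with $\xi|_{\gh^\flat}\in\nu(V)$, where $\nu$ is the moment map
of $\sigma$. Take for $Z'$ the union of their $R$--orbits.
\end{proof}

If $N=1$ the lemma holds trivially, with $W=V=0$ and $\sigma=\chi$.

\begin{theorem}\label{families}
Let $\cF$ be a connected family. Then $m(\Pi(\cF))<\infty$ if and only if
$c(\cF)=0$. In that case $m(\Pi(\cF))$ is bounded in terms of the complexity
of $\cF$.
\end{theorem}

\begin{proof}
We use induction on $d$. Suppose first that we are in case (a) of Proposition
\ref{mackey}. For almost all $\beta$, the pieces of $\cF_\beta$ have smaller
$d$ and have corank $c(\cF)$. Their number and complexity are bounded. If
$c(\cF)=0$, the induction hypothesis and (\ref{index}) bound
$m(\Pi(\cF_\beta))$ uniformly. If $c(\cF)\ne0$, they show that
$m(\Pi(\cF_\beta))=\infty$ for almost all $\beta$. This settles case (a).

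Now suppose that we are in case (b), as we must be when $d=0$. Let $\sigma_t$
be given by Lemma \ref{heis}. Put $M_t=M(\sigma_t)$,
$\Pi_t=\Ind\sigma_t$ and $k=\dim T$. As $\omega|_N$ is irreducible,
$\Pi(\cF)$ and $\int^\oplus\Pi_t\,dt$ have isomorphic commutants.

The data $(Q,L,S,V',f,\sigma')$ attached to the $\sigma_t$ in Sections
\ref{sec4} and \ref{sec5} fall into countably many classes under conjugacy
and equivalence. Indeed there are finitely many classes of $(Q,L)$. Each $L$
has countably many classes of reductive algebraic subgroups $S$, and each $S$
has countably many algebraic modules $\gm$ and symplectic modules $V$. These
determine $f$ and $\sigma'$, apart from a character of finite order and the
restriction of $\chi_t$ to a Levi factor of $H_t$. By Definition
\ref{fam-def}(ii) there are countably many possibilities for that
restriction.

Suppose that $m(\Pi(\cF))<\infty$. By Theorem \ref{reductive}(c) and
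countability, one fixed $\Pi^\flat\ne0$ embeds in $w_R$ copies of $\Pi_t$ for
all $t$ in a set $T_1$ of positive measure. Choosing the embeddings
measurably, we embed $\Pi^\flat\otimes L^2(T_1)$ in $w_R$ copies of
$\int^\oplus\Pi_t\,dt$. So $L^2(T_1)$ is finite dimensional, and $k=0$.

Suppose instead that $c(\cF)=0$. Write $Z(\cF)=W\times Z'$. Let $o'$ be the
generic orbit dimension in $Z'$, and let $r$ be the generic rank of the
resulting Nash map $\Sigma\to\gr_\C^*\git R_\C$. The Zariski closure of $Z'$
is irreducible and invariant, so $\dim Z'=o'+r$. For generic $t$ we have
$o(M_t)=o'$, and $r(M_t)$ has a constant value $r_0$ with $r\leqq r_0+k$.
Lemma \ref{heis} and (\ref{corank}) give
\begin{equation}\label{split}
c(\cF)=2k+\dim M_t-o'-2r=c(M_t)+2(k+r_0-r).
\end{equation}
Both terms on the right are nonnegative, so both vanish. By Proposition
\ref{geom} and countability, the $I(M_t)$ for generic $t$ run through
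countably many varieties of dimension $r_0$. A variety of dimension less than
$r$ has null preimage in $\Sigma$. So $r=r_0$, and again $k=0$.

Under either hypothesis, then, $T$ is a single point $t$, and the computation
(\ref{split}) reads $c(\cF)=c(M_t)$. The theorem now follows from parts (a)
and (b) of Theorem \ref{reductive}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The pieces of the one member family $(H,\chi)$ all have the corank given by
(\ref{single}). So the equivalence follows from Theorem \ref{families} and
(\ref{index}). The invariant differential operators act on the compactly
supported smooth sections and have formal adjoints there. For the order
filtration, their associated graded algebra embeds in $S(\gg/\gh)_\C$. So
Lemma \ref{wronski}, with $e=\delta=1$, gives the last assertion.
\end{proof}

\section{Weakly Symmetric Pseudo--Riemannian Manifolds}\label{sec7}

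We now specialize to the spaces that motivated the problem. First, the
Riemannian characterization of commutative spaces extends to every signature,
once ``multiplicity free'' is replaced by ``bounded multiplicities''.

\begin{corollary}\label{three}
Let $H\subset G$ be algebraic groups with $H$ reductive, and suppose that
$G/H$ has an invariant pseudo--Riemannian metric. Then the following are
equivalent.
\begin{itemize}
\item[(1)] $G/H$ is weakly commutative.
\item[(2)] $L^2(G/H)$ has bounded multiplicities.
\item[(3)] The $G$--invariant differential operators on $G/H$ commute.
\end{itemize}
\end{corollary}

\begin{proof}
The metric trivializes the half--densities, so Theorem \ref{main} gives
(1) $\Leftrightarrow$ (2) $\Rightarrow$ (3). Assume (3). As $H$ is reductive,
every element of $S(\gg/\gh)^H$ is the symbol of an invariant operator. So
these functions on $T^*(G/H)$ Poisson commute. The $H_\C$--module
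$\gh_\C^\perp$ is orthogonal, so its generic orbits are closed \cite{Lu1972}
and are separated by the invariant polynomials. The Hamiltonian vectors of
those polynomials therefore span the orthogonal of a generic $G$--orbit. That
orthogonal is then isotropic, which is (1).
\end{proof}

Next we have Selberg's theorem in arbitrary signature. Neither $G$ nor $H$ is
assumed reductive.

\begin{corollary}\label{selberg}
Let $H\subset G$ be algebraic groups. Let $s$ be a diffeomorphism of $G/H$,
possibly the identity, that fixes the base point and normalizes the action of
$G$. Suppose that $-\xi\in H\cdot s\xi$ for all $\xi$ in a nonempty open
subset of the cotangent space at the base point. Then $L^2(G/H)$ has bounded
multiplicities.

In particular this holds for every algebraic symmetric space. It also holds
if $G/H$ has an invariant pseudo--Riemannian metric and every nonnull tangent
vector is reversed by an element of $G$.
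\end{corollary}

\begin{proof}
Consider the $G$--invariant functions on $T^*(G/H)$ that are rational on the
fibers. They are closed under the Poisson bracket. By hypothesis and Zariski
density, each is fixed by $\xi\mapsto-s\xi$. That map reverses the symplectic
form, so all the brackets vanish. By Rosenlicht's theorem, the differentials
of these functions span the conormal space of a generic orbit. So the generic
orbits are coisotropic, and Theorem \ref{main} applies.
\end{proof}

\begin{corollary}\label{real-forms}
For algebraic $H\subset G$, boundedness of the multiplicities in $L^2(G/H)$
depends only on the pair $(\gg_\C,\gh_\C)$. It holds whenever $(\gg,\gh)$ is
the complexification, or a real form of the complexification, of an algebraic
Gelfand pair $(G_r,H_r)$ with $H_r$ compact. In particular it holds for every
nilmanifold in the real form families of {\rm \cite{WC2018}}.
\end{corollary}

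\begin{proof}
Weak commutativity depends only on $(\gg_\C,\gh_\C)$ and is preserved by
products and by complex conjugation. It holds for $G_r/H_r$ by Theorem
\ref{main}. For a nilmanifold $(N\rtimes H)/H$ in a real form family, the
representation on $L^2(N)$ depends only on the image of $H$ in
${\rm Aut}(N)$. The identity component of that image is algebraic.
\end{proof}

We close with three examples. The first and third are standard.

\begin{example}\label{ex1}
{\em The bound need not be $1$.} Let $N$ be the $3$--dimensional Heisenberg
group, with $H=\R^+$ acting by $(x,y,z)\mapsto(tx,t^{-1}y,z)$. This is a
Lorentz nilmanifold from \cite{WC2018}. The part of $L^2(N)$ with central
character $\psi$ is $\omega\otimes\sigma$, where $\sigma$ is the dilation
representation of $H$ on $L^2(\R)$. That is twice the regular representation
of $H$, so $m=2$. Products give $m=2^k$.\hfill$\diamondsuit$
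\end{example}

\begin{example}\label{ex2}
{\em The bound need not hold at every unitary representation.} Let
$n=2k\geqq4$, let $G=(\R^n\times(\R^n)^*)\rtimes SL(n;\R)$, and let
$H=Sp(k;\R)$. This is a real form of the complexification of
$(\C^n\rtimes SU(n),Sp(k))$. The latter is a Gelfand pair, because $Sp(k)$ is
transitive on spheres and $(SU(2k-1),Sp(k-1))$ is a Gelfand pair. So
$L^2(G/H)$ has bounded multiplicities.

Let $\pi$ be the irreducible representation of $G$ on $L^2$ of the orbit
$$
\{(x,y):x\ne0,\ y\ne0,\ \langle x,y\rangle=0\},
$$
with the vector group acting by multiplication operators. The two scalings
commute with $SL(n;\R)$ and have compact quotient, and the invariant measure
is homogeneous of degree $n-1$ in each. So the Sobolev inequality gives
$$
|\varphi(x,y)|\leqq p(\varphi)\,(|x|\,|y|)^{-(n-1)/2}(1+|x|)^{-2}
$$
for smooth vectors $\varphi$, with $p$ a continuous seminorm. Let
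$J:\R^n\to(\R^n)^*$ be the symplectic form. For $t\ne0$ the integrals
$\int_{\R^n}\varphi(x,tJx)\,dx$ converge. They define nonzero $H$--fixed
distribution vectors with disjoint supports. Thus
$\dim(\pi^{-\infty})^H=\infty$.\hfill$\diamondsuit$
\end{example}

\begin{example}\label{ex3}
{\em The groups must be algebraic.} Let $G=\C\rtimes\R$, where $t$ acts by
$e^{(1+\sqrt{-1})t}$, and let $H=\R\subset\C$. For generic
$\eta\in\gh^\perp$ we have $\dim G\cdot\eta=2$ and $\dim H\cdot\eta=1$. But
$L^2(G/H)$ is the direct integral of the $\Ind_\C^G\xi$ over a line of
characters $\xi$ of $\C$. Each spiral orbit meets that line infinitely often,
so the multiplicities are infinite.\hfill$\diamondsuit$
\end{example}

\begin{thebibliography}{FLMM2003}

\bibitem[AGM2016]{AGM2016} A. Aizenbud, D. Gourevitch \& A. Minchenko,
Holonomicity of relative characters and applications to multiplicity bounds
for spherical pairs, Selecta Math. {\bf 22} (2016); arXiv:1501.01479.

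\bibitem[vdB1987]{vdB1987} E. P. van den Ban, Invariant differential operators
on a semisimple symmetric space and finite multiplicities in a Plancherel
formula, Ark. Mat. {\bf 25} (1987).

\bibitem[Be1984]{Be1984} Y. Benoist, Multiplicit\'e un pour les espaces
sym\'etriques exponentiels, M\'em. Soc. Math. France {\bf 15} (1984).

\bibitem[B1988]{B1988} J. Bernstein, On the support of Plancherel measure,
J. Geom. Phys. {\bf 5} (1988).

\bibitem[BCR1998]{BCR1998} J. Bochnak, M. Coste \& M.-F. Roy, Real Algebraic
Geometry, Springer, 1998.

\bibitem[BT1971]{BT1971} A. Borel \& J. Tits, \'El\'ements unipotents et
sous-groupes paraboliques de groupes r\'eductifs I, Invent. Math. {\bf 12}
(1971).

\bibitem[ChG1997]{ChG1997} N. Chriss \& V. Ginzburg, Representation Theory and
Complex Geometry, Birkh\"auser, 1997.

\bibitem[CG1992]{CG1992} L. Corwin \& F. P. Greenleaf, Commutativity of
invariant differential operators on nilpotent homogeneous spaces with finite
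multiplicity, Comm. Pure Appl. Math. {\bf 45} (1992).

\bibitem[CGG1987]{CGG1987} L. Corwin, F. P. Greenleaf \& G. Gr\'elaud, Direct
integral decompositions and multiplicities for induced representations of
nilpotent Lie groups, Trans. Amer. Math. Soc. {\bf 304} (1987).

\bibitem[DKKS2021]{DKKS2021} P. Delorme, F. Knop, B. Kr\"otz \&
H. Schlichtkrull, Plancherel theory for real spherical spaces: construction
of the Bernstein morphisms, J. Amer. Math. Soc. {\bf 34} (2021).

\bibitem[vD2009]{vD2009} G. van Dijk, Introduction to Harmonic Analysis and
Generalized Gelfand Pairs, de Gruyter, 2009.

\bibitem[Di1957]{Di1957} J. Dixmier, Sur les repr\'esentations unitaires des
groupes de Lie alg\'ebriques, Ann. Inst. Fourier {\bf 7} (1957).

\bibitem[Di1977]{Di1977} J. Dixmier, Enveloping Algebras, North--Holland, 1977.

\bibitem[D1979]{D1979} M. Duflo, Op\'erateurs diff\'erentiels invariants sur
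un espace sym\'etrique, C. R. Acad. Sci. Paris {\bf 289} (1979).

\bibitem[D1982]{D1982} M. Duflo, Th\'eorie de Mackey pour les groupes de Lie
alg\'ebriques, Acta Math. {\bf 149} (1982).

\bibitem[D1986]{D1986} M. Duflo, in Open Problems in Representation Theory of
Lie Groups (T. Oshima, ed.), Katata, 1986.

\bibitem[FLMM2003]{FLMM2003} H. Fujiwara, G. Lion, B. Magneron \& S. Mehdi,
A commutativity criterion for certain algebras of invariant differential
operators on nilpotent homogeneous spaces, Math. Ann. {\bf 327} (2003).

\bibitem[Ge2026]{Ge2026} Y. Ge, Multiplicity one and van Dijk's conjecture for
connected complex symmetric spaces, arXiv:2610.14540.

\bibitem[GS1984]{GS1984} V. Guillemin \& S. Sternberg, Multiplicity-free
spaces, J. Differential Geom. {\bf 19} (1984).

\bibitem[HTT2008]{HTT2008} R. Hotta, K. Takeuchi \& T. Tanisaki, $D$--Modules,
Perverse Sheaves, and Representation Theory, Birkh\"auser, 2008.

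\bibitem[Ki2021]{Ki2021} M. Kitagawa, Uniformly bounded multiplicities,
polynomial identities and coisotropic actions, arXiv:2109.05555.

\bibitem[KO2013]{KO2013} T. Kobayashi \& T. Oshima, Finite multiplicity
theorems for induction and restriction, Adv. Math. {\bf 248} (2013).

\bibitem[LXY2026]{LXY2026} Y. Li, J. Xiao \& J. Yu, Regularity and the Gelfand
property for complex symmetric pairs, arXiv:2608.18928.

\bibitem[Li1990]{Li1990} R. L. Lipsman, Induced representations of completely
solvable Lie groups, Ann. Scuola Norm. Sup. Pisa {\bf 17} (1990).

\bibitem[Li1993]{Li1993} R. L. Lipsman, The Plancherel formula for homogeneous
spaces with polynomial spectrum, Pacific J. Math. {\bf 159} (1993).

\bibitem[Li1996]{Li1996} R. L. Lipsman, Orbital symmetric spaces and finite
multiplicity, J. Funct. Anal. {\bf 135} (1996).

\bibitem[Lo2009]{Lo2009} I. V. Losev, On fibers of algebraic invariant moment
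maps, Transform. Groups {\bf 14} (2009).

\bibitem[Lu1972]{Lu1972} D. Luna, Sur les orbites ferm\'ees des groupes
alg\'ebriques r\'eductifs, Invent. Math. {\bf 16} (1972).

\bibitem[Lu1973]{Lu1973} D. Luna, Slices \'etales, M\'em. Soc. Math. France
{\bf 33} (1973).

\bibitem[P1972]{P1972} N. S. Poulsen, On $C^\infty$--vectors and intertwining
bilinear forms for representations of Lie groups, J. Funct. Anal. {\bf 9}
(1972).

\bibitem[R2003]{R2003} L. G. Rybnikov, On the commutativity of weakly
commutative Riemannian homogeneous spaces, Funct. Anal. Appl. {\bf 37} (2003).

\bibitem[SV2017]{SV2017} Y. Sakellaridis \& A. Venkatesh, Periods and Harmonic
Analysis on Spherical Varieties, Ast\'erisque {\bf 396} (2017).

\bibitem[S1956]{S1956} A. Selberg, Harmonic analysis and discontinuous groups
in weakly symmetric Riemannian spaces with applications to Dirichlet series,
J. Indian Math. Soc. {\bf 20} (1956).

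\bibitem[V2001]{V2001} E. B. Vinberg, Commutative homogeneous spaces and
co-isotropic symplectic actions, Russian Math. Surveys {\bf 56} (2001).

\bibitem[Wa1992]{Wa1992} N. R. Wallach, Real Reductive Groups II, Academic
Press, 1992.

\bibitem[W2007]{W2007} J. A. Wolf, Harmonic Analysis on Commutative Spaces,
Amer. Math. Soc., 2007.

\bibitem[WC2018]{WC2018} J. A. Wolf \& Z. Chen, Weakly symmetric
pseudo--Riemannian nilmanifolds, arXiv:1806.07847.

\end{thebibliography}

\end{document}
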